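\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\arabic*{$^\circ$}.}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sli}{\mathcal{P}}
\newcommand{\surf}{\mathbf{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sim}{Sim}
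\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CBr}{CBr}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\EG}{EG}
\newcommand{\EGp}{\EG^\circ}
\newcommand{\Stap}{\Stab^\circ}
\newcommand{\Staa}{\Stab^{\mathrm{alg}}}

\title{Exchange graphs and non-simply connected stability spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a quiver with four vertices and a rigid, Jacobi-finite potential
for which the principal component of the space of stability conditions on the
CY-$3$ Ginzburg category is not simply connected.
The cause is a relation between spherical twists which is invisible to mutation.
The same relation shows that the cluster braid group acts unfaithfully
for infinitely many connected quivers with maximal green sequences.
We go on to show that the first non-trivial homotopy group of such a principal component
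can occur in any positive degree, and that spherical twist groups
have every finiteness length $k\geq1$.
In particular, the spherical twist group of local $\PP^1\times\PP^1$
is not finitely presented.

\vskip .3cm
\noindent{\it Key words:} exchange graph, stability condition, spherical twist,
quiver with potential
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns three objects attached to a quiver with
non-degenerate potential $(Q,W)$ through the finite-dimensional derived category
$\D(W)$ of its CY-$3$ Ginzburg algebra.
They are the exchange graph $\EGp(W)$ of reachable hearts,
the Seidel--Thomas braid group $\Br(W)$, generated by the twists $\phi_i$ in the simple modules,
and the principal component $\Stap(W)$ of Bridgeland's space of stability conditions.

The quotient $\EGp(W)/\Br(W)$ is the cluster exchange graph.
King--Qiu \cite{KQ1} proved this for acyclic quivers in every Calabi--Yau dimension $N\geq3$,
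and Keller--Nicol\'as for quivers with potential (see \cite[Thm.~5.6]{K}).
So the quotient is governed by quiver mutation, and one wants to know whether
the same is true of $\EGp(W)$ and $\Br(W)$ themselves.
The expected answer has a topological and an algebraic form.
The topological form is that $\Stap(W)$ is simply connected.
This is the analogue of Bridgeland's conjecture for K3 surfaces (\cite{B2}, cf.\ \cite{B3}),
and it is the property which lets one compute groups of auto-equivalences as fundamental groups.
The algebraic form is that the natural surjection
\begin{equation}\label{eq:CBr}
  \CBr(Q)\longrightarrow \Br(W)
\end{equation}
from the cluster braid group of \cite{KQ2}, which is defined by mutation alone,
is an isomorphism (cf.\ \cite{Q2}).

In the Dynkin case $\Stap$ is even contractible, by Qiu--Woolf \cite{QW},
and unpunctured marked surfaces are the subject of \cite{KQ2}.
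Recently Chen--Huang--Qiu--Yu \cite{C1} found non-contractible components of stability spaces.
Their obstruction lies in the higher homotopy groups,
so it leaves both expectations open.

Our first main result (Theorem~\ref{thm:main}) is that simple connectivity fails.
Let $T$ be the quiver with vertices $1,2,3,4$ and arrows
\begin{equation}\label{eq:T}
 x,y\colon 1\to2,\quad p\colon 2\to3,\quad q\colon 3\to1,\quad
 r\colon 2\to4,\quad s\colon 4\to1,\quad u\colon 3\to4,
\end{equation}
and let $W=xpq+yrs$. Then
\[
  \pi_1\Stap(W)\neq1 .
\]
The potential is rigid, its Jacobian algebra is finite dimensional and gentle,
and $T$ has a maximal green sequence.
The essential loop comes from an explicit relation in $\Br(W)$, namely
\begin{equation}\label{eq:rel}
  aba=bab,\qquad\text{where}\quad
  a=(\phi_1\phi_2)\,\phi_3\,(\phi_1\phi_2)^{-1},\quad
  b=(\phi_1\phi_2)^{-1}\phi_4\,(\phi_1\phi_2).
\end{equation}

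To detect the loop, we show (Proposition~\ref{pp:cover}) that any second non-degenerate
potential $W'$ determines a covering of the algebraic locus $\Staa(W)\subset\Stap(W)$,
that is, of the open set swept out by the reachable hearts.
The covering is non-trivial as soon as some relation in $\Br(W)$ fails in $\Br(W')$.
Geiss--Labardini-Fragoso--Schr\"oer \cite{GLS} discovered that $T$ has a second
non-degenerate potential, and \eqref{eq:rel} turns out to distinguish the two.

A criterion for non-degeneracy (Proposition~\ref{pp:graded})
carries this argument to every quiver $Q$ obtained from $T$ by attaching new vertices
without creating new oriented cycles.
For all these quivers, \eqref{eq:CBr} is not injective and $\Staa(W)$ is not simply connected
(Theorem~\ref{thm:family}).
For $T$ itself we have $\Staa(W)=\Stap(W)$, by Bridgeland--Smith \cite{BS}.
For the larger connected quivers we do not know whether the loop survives in all of $\Stap(W)$.

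Note that $(T,W)$ comes from the torus $\surf_1$ with one boundary component and one marked point.
Thus $\surf_1$ must be excepted from the simple connectivity theorem of \cite{KQ2}
and from the isomorphism \eqref{eq:CBr} obtained there.
For this reason our proof of Theorem~\ref{thm:main} makes no use of \cite{KQ2}.

Our second main result (Theorem~\ref{thm:tori}) places the example in a sequence.
For the torus $\surf_m$ with $m\geq1$ marked points on one boundary component, we show that
\[
  \pi_i\Stap=0\quad (i<m),\qquad \pi_m\Stap\ \text{is not finitely generated},
\]
and that $\Br$ is of type $F_{m+1}$ but not $F_{m+2}$.
For $m=1$ this confirms Theorem~\ref{thm:main} by a different method,
while for $m\geq2$ it agrees with \cite{KQ2}.
Non-contractibility for $m\geq2$ already follows from \cite{C1},
and we borrow from there the passage to a hyperplane arrangement and its localisation.
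The failure of finiteness follows the pattern of Bestvina--Brady \cite{BB} and
Dimca--Papadima--Suciu \cite{DPS};
a related failure for principal strata of abelian differentials appears in \cite{C2}.

Finally, by letting the potential vary, we show (Theorem~\ref{thm:nfp}) that
$\Br(W)$ is not finitely presented whenever $Q$ contains the quiver of local
$\PP^1\times\PP^1$ as a full subquiver.
Hence the finite presentations known for Dynkin quivers and for surfaces
(\cite{QW}, \cite{QZ}) have no analogue in general.

\section{Preliminaries}

We work over $\CC$ and compose paths from left to right.
Let $Q$ be a finite quiver with vertices $1,\dots,n$ and without loops or $2$-cycles.
A \emph{potential} $W$ is a possibly infinite linear combination of oriented cycles,
taken up to rotation.
It is \emph{non-degenerate} if no sequence of mutations of $(Q,W)$ creates a $2$-cycle,
and \emph{Jacobi-finite} if its completed Jacobian algebra is finite dimensional.
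The \emph{deformation space} $\Def(Q,W)$ is the quotient of the space of potentials
by the image of the Jacobian ideal, and $W$ is \emph{rigid} if $\Def(Q,W)=0$.
See \cite{DWZ} for these notions.

The category $\D(W)$ is CY-$3$.
Its canonical heart $\h_W$ consists of the nilpotent representations of $Q$ which satisfy
the relations $\partial_cW=0$, for all arrows $c$ (\cite{KY}).
The simples $S_1,\dots,S_n$ are spherical, and $\dim\Ext^1(S_i,S_j)$ is the number of
arrows $i\to j$.
Hence the Grothendieck group $\ZZ^n$, with basis $e_i=[S_i]$, and its Euler form
\[
  \chi(e_i,e_j)=\#\{j\to i\}-\#\{i\to j\}
\]
do not depend on $W$.
For $X\in\D(W)$ we write $X_j$ for the total cohomology of $X$ at the vertex $j$.
This is an exact functor to graded vector spaces.

\subsection{Tilting}

We use the notation of \cite{KQ1}.
Thus $\Sim\h$ is the set of simples of a heart $\h$,
the forward and backward tilts at a simple $S$ are $\h^\sharp_S$ and $\h^\flat_S$,
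and hearts are ordered so that $\h\leq\h^\sharp_S\leq\h[1]$.
The graph $\EGp(W)$ consists of the hearts obtained from $\h_W$ by simple tilts.
We will need the following known facts.

\begin{proposition}\label{pp:facts}
Let $W$ be non-degenerate and $\h\in\EGp(W)$.
\begin{enumerate}
\item The heart $\h$ has finite length and has $n$ simples, all spherical.
For distinct simples, $\dim\Ext^1(X,S)=\max(0,-\chi(X,S))$.
\item The simples of $\h^\sharp_S$ are $S[1]$ and, for each other simple $X$,
its universal extension by $S$, which has class $[X]+\dim\Ext^1(X,S)\,[S]$.
The dual statement holds for $\h^\flat_S$.
Forward tilting at $S$ and then at $S[1]$ gives $\phi_S^{-1}(\h)$,
where $\phi_S$ is the twist in $S$.
\item If $\K\in\EGp(W)$ lies in the interval $\h\leq\K\leq\h[1]$,
then each $S\in\Sim\K$ lies in $\h$ or in $\h[1]$.
Exactly one tilt of $\K$ at $S$ stays in the interval:
the forward tilt in the first case and the backward tilt in the second.
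\item If $W$ is Jacobi-finite, then there is a map $\alpha$ from $\EGp(W)$ to the
cluster tilting objects of the cluster category,
which sends both tilts at a simple to the mutation at the corresponding summand,
and which is injective on the interval from $\h$ to $\h[1]$.
\end{enumerate}
\end{proposition}

Here $1^\circ$ and $2^\circ$ come from \cite{KY}, \cite[Prop.~5.4]{KQ1} and \cite[Sec.~7]{BS},
while $3^\circ$ is \cite[Lem.~3.8]{KQ1}.
For $4^\circ$ see \cite[Prop.~2.9]{A}, \cite[Thm.~5.6]{K} and \cite[Sec.~4]{BY}.

\begin{lemma}\label{lem:interval}
Let $W$ be non-degenerate and Jacobi-finite.
If $\h,\K\in\EGp(W)$ and $\h\leq\K\leq\h[1]$,
then some sequence of simple tilts leads from $\h$ to $\K$ within this interval.
\end{lemma}

\begin{proof}
Take any path from $\h$ to $\K$ and apply $\alpha$.
By $3^\circ$, the resulting sequence of mutations lifts to a path from $\h$
which stays in the interval.
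By $4^\circ$, this path ends at $\K$.
\end{proof}

\subsection{Stability conditions}

We write stability conditions as $\sigma=(Z,\sli)$, and recall that
$\sigma\mapsto Z$ is a local homeomorphism (\cite{B1}).
For $\h\in\EGp(W)$, let $V(\h)$ be the set of $\sigma$ for which the simples of $\h$
are semistable with phases in some open interval $(\varphi,\varphi+1)$.
In that case $\h=\sli(\varphi,\varphi+1]$.
The set $V(\h)$ is open, and the coordinates $w=\log(\text{mass})+i\pi(\text{phase})$
of the simples identify it with the convex domain
\begin{equation}\label{eq:domain}
  \{w\in\CC^n : |\operatorname{Im}w_i-\operatorname{Im}w_j|<\pi \text{ for all } i,j\}
\end{equation}
(cf.\ \cite[Lem.~5.2]{B3}). The \emph{algebraic locus} is
\[
  \Staa(W)=\bigcup_{\h\in\EGp(W)}V(\h).
\]

\begin{lemma}\label{lem:numerical}
Let $\h=\sli(\varphi,\varphi+1]$ and let $\K$ be a finite length heart with $\h\leq\K\leq\h[1]$.
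Suppose that $\varphi<\psi<\varphi+1$ and that
$\theta=\operatorname{Im}(e^{-i\pi\psi}Z)$ is positive on $\Sim\K$.
Then $\K=\sli(\psi,\psi+1]$.
\end{lemma}

\begin{proof}
The heart $\K$ is the forward tilt of $\h$ at the torsion pair with
torsion part $\mathcal T=\h\cap\K$ and torsion-free part $\mathcal F=\h\cap\K[-1]$.
So $\theta$ is positive on the non-zero objects of $\mathcal T$ and negative on those of $\mathcal F$.
Let $X\in\h$ be semistable.
If its phase exceeds $\psi$, then $\theta$ is positive on its non-zero quotients,
so $X\in\mathcal T$.
Otherwise $\theta\leq0$ on its subobjects, so $X\in\mathcal F$.
Thus $\sli(\psi,\psi+1]\subset\K$, and an inclusion of hearts is an equality.
\end{proof}

For example, take $\varphi=0$ and $\psi=\frac12$, with $Z(S)=\varepsilon+i$ for one simple $S$
and $Z=-1+i$ on the others.
For small $\varepsilon>0$ the lemma shows that
\begin{equation}\label{eq:overlap}
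  V(\h)\cap V(\h^\sharp_S)\neq\emptyset .
\end{equation}
Hence $\Staa(W)$ is connected.
The \emph{principal component} $\Stap(W)$ is the component of $\Stab\D(W)$ which contains it.

\section{Twist functors and braid groups}

In this section $W$ is any potential.
A spherical object $S$ defines an auto-equivalence $\phi_S$ (\cite{ST}), with
\begin{align*}
 \phi_S(X)&=\Cone\bigl(S\otimes\Hom^\bullet(S,X)\to X\bigr),\\
 \phi_S^{-1}(X)&=\Cone\bigl(X\to S\otimes\Hom^\bullet(X,S)^\vee\bigr)[-1].
\end{align*}
We have $\phi_S(S)=S[-2]$, and $g\phi_Sg^{-1}$ agrees with $\phi_{g(S)}$ on objects,
for any auto-equivalence $g$.

Let $\mathbb F$ be the free group on $t_1,\dots,t_n$,
acting on isomorphism classes of objects by $t_i\mapsto\phi_i=\phi_{S_i}$.
As usual, we disregard auto-equivalences which fix all the simples.

\begin{definition}
A word $w\in\mathbb F$ is a \emph{relation for $W$} if $w(S_i)\cong S_i$ for all $i$.
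The \emph{Seidel--Thomas braid group} $\Br(W)$ is the quotient of $\mathbb F$ by the relations.
\end{definition}

A relation commutes with each $\phi_i$ on objects.
So the relations form the kernel of the action of $\mathbb F$ on the set of objects $v(S_i)[k]$,
for $v\in\mathbb F$ and $k\in\ZZ$.
We call these objects \emph{standard}.
The twist in $v(S_i)[k]$ is the element $v\phi_iv^{-1}$ of $\Br(W)$.

\begin{lemma}\label{lem:criterion}
Let $A,B$ be standard objects with $A_j\neq0=B_j$ for some vertex $j$,
and let $d=\dim\Hom^\bullet(A,B)$. Then, in $\Br(W)$,
\begin{enumerate}
\item $\phi_A\phi_B=\phi_B\phi_A$ if and only if $d=0$;
\item $\phi_A\phi_B\phi_A=\phi_B\phi_A\phi_B$ if and only if $d=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The `if' statements are in \cite[Sec.~2c]{ST}.
For the converses we use an observation from \cite[Sec.~10.1]{KQ1}:
if $C$ is spherical and $\phi_B(C)\cong C[-2]$, then $C$ is a shift of $B$.
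Indeed, the map $C\to\phi_B(C)$ must vanish,
so $C$ is a summand of $B\otimes\Hom^\bullet(B,C)$.

In case $1^\circ$, this applies to $C=\phi_A(B)$.
Hence $0=\dim C_j=d\cdot\dim A_j$.
In case $2^\circ$, it applies to $C=\phi_A\phi_B(A)$,
so $\phi_B(A)$ is a shift of $\phi_A^{-1}(B)$.
Comparing these at the vertex $j$ gives $\dim A_j=d\cdot\dim A_j$.
\end{proof}

\begin{lemma}\label{lem:open}
For each $w\in\mathbb F$, the condition that $w$ is a relation for $W$ involves
only finitely many coefficients of $W$, and is Zariski open in them.
\end{lemma}

\begin{proof}
The category $\D(W)$ is that of twisted complexes over the $A_\infty$-algebra
$\bigoplus_{i,j}\Hom^\bullet(S_i,S_j)$.
The underlying graded space is independent of $W$, and each product is a polynomial in
finitely many coefficients of $W$ (\cite[Appendix]{KY}).
The functors $\phi_i^{\pm1}$ are given on twisted complexes by universal formulae
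(\cite[Ch.~I.5]{S}).
So $w(S_i)$ is a twisted complex $\bigoplus_j U_j\otimes S_j$
in which the finite-dimensional graded spaces $U_j$ are independent of $W$
and the differential is polynomial in finitely many coefficients.

Now $w(S_i)_j$ is the cohomology of $U_j$ with respect to the $\mathrm{id}_{S_j}$-component
of the differential.
Thus $w(S_i)\cong S_i$ if and only if $U_i$ has Euler characteristic $1$
and all these cohomology groups vanish apart from $H^0(U_i)$.
The first condition is independent of $W$ and the second is open.
\end{proof}

\section{Potentials}

Rigid potentials are non-degenerate (\cite{DWZ}).
We need a version of this which allows some deformations.

\begin{proposition}\label{pp:graded}
Give each arrow of $Q$ an integer degree, and suppose that every cycle in $W$ has degree $0$.
If $\Def(Q,W)$ is finite dimensional and is spanned by cycles of positive degree,
then $W$ is non-degenerate.
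\end{proposition}

\begin{proof}
We first check that the hypotheses persist under a mutation.
In the premutation, give a composite arrow $[cd]$ the degree $\deg c+\deg d$
and a reversed arrow $c^*$ the degree $-\deg c$.
The new potential has degree $0$.
Its reduction to a potential $\widetilde W$ without quadratic terms, on a quiver $\widetilde Q$,
can be made by a degree-preserving substitution
(the graded splitting theorem, \cite[Sec.~6]{AO}).
By \cite[Prop.~6.9]{DWZ}, we have $\Def(Q,W)\cong\Def(\widetilde Q,\widetilde W)$.
This isomorphism is induced by $cd\mapsto[cd]$, followed by that substitution,
so it preserves degrees.

It remains to see that $\widetilde Q$, which has no loops, has no $2$-cycles.
Suppose that there is one, and let $(Q',W')$ be the restriction of
$(\widetilde Q,\widetilde W)$ to its two vertices.
Then $\Def(Q',W')$ is a quotient of $\Def(\widetilde Q,\widetilde W)$,
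so it too is finite dimensional and spanned by cycles of positive degree.
All terms of $W'$ have length at least $4$.
Hence the $2$-cycles form a basis of the quotient of $\Def(Q',W')$ by the longer cycles,
and so they all have positive degree.
Every cycle in $Q'$ is a product of $2$-cycles, so has positive degree.
This forces $W'=0$. But then $\Def(Q',W')$ is infinite dimensional, a contradiction.
\end{proof}

\begin{definition}
An \emph{acyclic extension} of the quiver $T$ in \eqref{eq:T} is a finite quiver $Q$
which contains $T$ as a full subquiver and all of whose oriented cycles lie in $T$.
On such a quiver we consider the two potentials
\begin{equation}\label{eq:pots}
  W=xpq+yrs,\qquad W'=xpq+xrs+ypus .
\end{equation}
\end{definition}

For instance, one may take any acyclic quiver and join it to $T$ by any arrows pointing towards $T$.

\begin{lemma}\label{lem:pots}
On any acyclic extension of $T$, the potential $W$ is rigid and Jacobi-finite,
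and both $W$ and $W'$ are non-degenerate.
\end{lemma}

\begin{proof}
Every cycle alternates between the arrows $x,y$ and the paths
$P=pq$, $R=rs$, $U=pus$ from $2$ to $1$.

The relations for $W$ are $pq=rs=qx=xp=sy=yr=0$.
They give $P=R=xU=Uy=0$, so they kill every cycle, up to rotation,
and every sufficiently long path in $T$.
A path in $Q$ cannot return to $T$ after leaving it.
Thus $W$ is rigid and Jacobi-finite.

The relations for $W'$ include
\[
  pq+rs=0,\quad pus=0,\quad xp=0,\quad sx=0,\quad syp=0 .
\]
They give $U=0$, $R=-P$ and $xP=0$, so $\Def(Q,W')$ is spanned by the powers of $yP$.
Moreover $(yP)^2=-yr(syp)q=0$, so it is spanned by $yP$.
Now apply Proposition~\ref{pp:graded}, with $\deg y=1$, $\deg u=-1$
and all other arrows of degree $0$.
\end{proof}

\begin{proposition}\label{pp:relation}
On any acyclic extension of $T$, the relation \eqref{eq:rel} holds in $\Br(W)$
and fails in $\Br(W')$.
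\end{proposition}

\begin{proof}
The elements $a$ and $b$ are the twists in
\[
  A=\phi_1\phi_2(S_3),\qquad B=\phi_2^{-1}\phi_1^{-1}(S_4).
\]
We compute these objects for both potentials.
We display a representation with one-dimensional spaces by its non-zero arrows.

First, $\phi_2(S_3)$ is the module $M=(2\xrightarrow{p}3)$.
There are no maps between $M$ and $S_1$.
Also $\Ext^1(M,S_1)=0$, because the derivative with respect to $x$ forces $q=0$ in any extension.
Since $\chi(S_1,M)=-1$, the space $\Hom^\bullet(S_1,M)=\Ext^1(S_1,M)$ is one-dimensional,
and $A$ is the non-split extension. As $xp=0$, we get
\[
  A=(1\xrightarrow{y}2\xrightarrow{p}3)\qquad\text{for both $W$ and $W'$.}
\]
Dually, $\phi_1^{-1}(S_4)$ is $N=(4\xrightarrow{s}1)$.
Both potentials impose $rs=0$ on modules which vanish at $3$, so $\Ext^1(S_2,N)=0$,
and $B$ is the unique non-split extension of $N$ by $S_2$.
The relation which selects it is $sy=0$ for $W$, but $sx=0$ for $W'$. Thus
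\[
  B=(4\xrightarrow{s}1\xrightarrow{x}2)\quad\text{for $W$},\qquad
  B=(4\xrightarrow{s}1\xrightarrow{y}2)\quad\text{for $W'$}.
\]
In both cases $\chi(A,B)=-1$ and $A_3\neq0=B_3$.

For $W'$, the module $(1\xrightarrow{y}2)$ is a quotient of $A$ and a submodule of $B$.
So $\Hom(A,B)\neq0$, and hence $\dim\Hom^\bullet(A,B)\geq3$.

For $W$, the restrictions of $A$ and $B$ to the vertices $1,2$ admit no non-zero maps
in either direction, so $\Hom(A,B)=0=\Hom(B,A)$.
An extension of $B$ by $A$ is given by four scalars $\eta_x,\eta_y,\eta_p,\eta_s$,
one for each arrow from the support of $B$ to the support of $A$.
The relations $xp=0$ and $sy=0$ impose
\[
  \eta_x+\eta_p=0,\qquad \eta_s+\eta_y=0 .
\]
The split extensions form the image of $\Hom(B_1,A_1)\oplus\Hom(B_2,A_2)$,
which is two-dimensional because $\Hom(B,A)=0$.
Thus $\Ext^1(B,A)=0$.
By the CY-$3$ property, $\Hom^\bullet(A,B)$ is concentrated in degree $1$,
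so it has dimension $-\chi(A,B)=1$.

Both claims now follow from Lemma~\ref{lem:criterion}.
\end{proof}

\section{Exchange graphs and change of potential}

Let $W$ and $W'$ be any two non-degenerate potentials on a quiver $Q$.
Say that $\h\in\EGp(W)$ and $\h'\in\EGp(W')$ \emph{match}
if their simples have the same classes in $\ZZ^n$.
By $1^\circ$ and $2^\circ$ of Proposition~\ref{pp:facts},
matching hearts still match after tilting both, in the same direction, at corresponding simples.

\begin{definition}
The \emph{joint exchange graph} $\G$ consists of the pairs $(\h,\h')$
obtained from $(\h_W,\h_{W'})$ by such simultaneous tilts.
\end{definition}

The group $\mathbb F$ acts on matching pairs, because its action on $\ZZ^n$ depends only on $\chi$,
and this action commutes with simultaneous tilts.
By Proposition~\ref{pp:facts}, each $t_i^{-1}$ moves the initial pair within $\G$.
Hence $\mathbb F$ preserves $\G$.
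In the same way, the shift preserves $\G$ provided that
\begin{equation}\label{eq:shift}
  (\h_W[1],\h_{W'}[1])\in\G .
\end{equation}

\begin{lemma}\label{lem:green}
Condition \eqref{eq:shift} holds if $Q$ is an acyclic extension of $T$.
\end{lemma}

\begin{proof}
For $Q=T$, the rule in Proposition~\ref{pp:facts} shows that we may tilt forwards successively
at simples of classes
\[
  e_3,\quad e_2+e_3,\quad e_1+e_2+e_3,\quad e_1,\quad e_1+e_4,\quad e_2,\quad e_4,
\]
and that the final simples have classes $-e_1,\dots,-e_4$.
All the listed classes are positive, so by $3^\circ$ the hearts stay between
the canonical heart and its shift. Hence the last one is that shift.

In general, order the strongly connected components of $Q$
(namely $T$ and single vertices) so that arrows go from earlier to later ones.
Tilt through the components in this order, using the sequence above for $T$.
At each step, if $S$ is the tilted simple and $X$ is a simple belonging to another component,
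then $\chi(X,S)\geq0$, so $X$ is unchanged.
We again arrive at the shift.
\end{proof}

For $(\h,\h')\in\G$, both $V(\h)$ and $V(\h')$ are identified with the domain \eqref{eq:domain}.
Let $V(\h,\h')\subset V(\h)\times V(\h')$ be the graph of the resulting homeomorphism, and set
\[
  Y=\bigcup_{(\h,\h')\in\G}V(\h,\h')\;\subset\;\Staa(W)\times\Staa(W').
\]
The next lemma says that these graphs agree on all overlaps.
Note that two hearts of one stability condition may be separated by infinitely many walls.

\begin{lemma}\label{lem:glue}
Suppose that $W$ is Jacobi-finite and that \eqref{eq:shift} holds.
If $(\sigma,\sigma')\in Y$ and $\sigma\in V(\K)$ for some $\K\in\EGp(W)$,
then there is a unique $\K'$ with $(\K,\K')\in\G$ and $(\sigma,\sigma')\in V(\K,\K')$.
It is $\K'=\sli'(\psi,\psi+1]$, whenever the simples of $\K$ have phases in $(\psi,\psi+1)$.
\end{lemma}

\begin{proof}
The last formula holds for any such $\K'$, which gives uniqueness.
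Let $(\sigma,\sigma')\in V(\h,\h')$, where the simples of $\h$ and $\h'$ have phases in
$(\varphi,\varphi+1)$.
Note that $\sigma$ and $\sigma'$ have the same central charge $Z\colon\ZZ^n\to\CC$.
After perturbing $\psi$ and shifting the pair $(\h,\h')$,
we may assume that $\varphi<\psi<\varphi+1$.
Then $\h\leq\K\leq\h[1]$.

By Lemma~\ref{lem:interval}, there is a sequence of tilts from $\h$ to $\K$ within this interval.
Apply the same sequence to $\h'$, to obtain a pair $(\K,\K')\in\G$.
By $3^\circ$ of Proposition~\ref{pp:facts}, whether a tilt stays in the interval
depends only on its direction and on the sign of the class of the simple,
in the basis given by $\Sim\h$.
Hence $\h'\leq\K'\leq\h'[1]$.

Now $\operatorname{Im}(e^{-i\pi\psi}Z)$ is positive on $\Sim\K$, and so on $\Sim\K'$.
Lemma~\ref{lem:numerical} gives $\K'=\sli'(\psi,\psi+1]$.
Thus the simples of $\K'$ are $\sigma'$-semistable,
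with the same masses and phases as those of $\K$.
\end{proof}

\begin{proposition}\label{pp:cover}
Suppose that $W$ is Jacobi-finite and that \eqref{eq:shift} holds.
Then $Y$ is a connected covering space of $\Staa(W)$.
If some relation for $W$ is not a relation for $W'$,
then $\Staa(W)$ is not simply connected.
\end{proposition}

\begin{proof}
The space of pairs $(\sigma,\sigma')$ with equal central charges maps to $\Stab\D(W)$
by a local homeomorphism.
Each $V(\K,\K')$ is the image of a section over $V(\K)$, so it is open in $Y$.
By Lemma~\ref{lem:glue}, the preimage of $V(\K)$ in $Y$ is the disjoint union of
the $V(\K,\K')$ with $(\K,\K')\in\G$.
So $Y$ is a covering space.
Applying the construction of \eqref{eq:overlap} in both categories shows that
the sets $V(\h,\h')$ for adjacent vertices of $\G$ intersect.
Hence $Y$ is connected.

Let $w$ be a relation for $W$ but not for $W'$.
Then $w$ acts trivially on $\ZZ^n$, so if it fixed $\h_{W'}$ it would fix each of its simples.
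Thus $(\h_W,\h_{W'})$ and $(\h_W,w\h_{W'})$ are distinct vertices of $\G$,
and the covering has more than one sheet.
\end{proof}

\section{Main results}

Recall from \cite[Sec.~2]{KQ2} that the cluster exchange groupoid is the path groupoid of
the oriented cluster exchange graph, modulo square, pentagon and hexagon relations
which are read off from the quivers.
The cluster braid group $\CBr(Q)$ is generated in this groupoid by the $n$ two-cycles
at the initial seed.
We only need to know that, for every non-degenerate potential,
these relations lift to closed paths of hearts,
so that there is a surjection \eqref{eq:CBr} matching the standard generators.

\begin{theorem}\label{thm:family}
Let $Q$ be any acyclic extension of $T$, with the rigid Jacobi-finite potential $W=xpq+yrs$.
\begin{enumerate}
\item The algebraic locus $\Staa(W)$ is not simply connected.
\item The map $\CBr(Q)\to\Br(W)$ is not injective.
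\item The squares, pentagons and hexagons do not normally generate $\pi_1\EGp(W)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:pots}, both potentials in \eqref{eq:pots} are non-degenerate.
By Proposition~\ref{pp:relation}, the word $w=aba(bab)^{-1}$ is a relation for $W$ and not for $W'$.
So $1^\circ$ follows from Lemma~\ref{lem:green} and Proposition~\ref{pp:cover}.
For $2^\circ$, the word $w$ is non-trivial in $\CBr(Q)$,
because its image in $\Br(W')$ is non-trivial.
For $3^\circ$, the projection $\G\to\EGp(W)$ is a connected covering of graphs
with more than one sheet, and each of these polygons lifts to a closed path in $\G$.
\end{proof}

\begin{theorem}\label{thm:main}
For the quiver $T$ with potential $W=xpq+yrs$,
the principal component $\Stap(W)$ is not simply connected.
\end{theorem}

\begin{proof}
A triangulation of $\surf_1$ has two internal triangles, with sides $1,2,3$ and $1,2,4$,
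and one boundary triangle, which contains the arcs $3$ and $4$.
Its quiver with potential, in the sense of \cite{L}, is $(T,W)$.

By Bridgeland--Smith \cite[Thms.~1.2 and 11.2]{BS},
the quotient of $\Stap(W)$ by the auto-equivalences preserving $\EGp(W)$
is a moduli space of quadratic differentials.
Here they live on curves of genus one, and have three simple zeros and one triple pole.
The identification is equivariant for the rotation actions,
and a differential without horizontal saddle trajectories corresponds to
a point of some $V(\h)$, with $\h\in\EGp(W)$.
A differential has only countably many saddle connections,
so some rotation of it has no horizontal one.
Each $V(\h)$ is invariant under rotation, and therefore $\Stap(W)=\Staa(W)$.
Now apply Theorem~\ref{thm:family}.
\end{proof}

\begin{remark}
The differentials above can be written uniquely as $(\eta+c\xi+d)\,(\mathrm d\xi/\eta)^2$
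on the curve $\eta^2=\xi^3+e\xi+f$.
The conditions on $(c,d,e,f)$ are that the curve is smooth and is transverse to
the line $\eta+c\xi+d=0$.
They define the discriminant complement of the boundary singularity $F_4$ (\cite{Ar}),
which is aspherical by \cite{De}.
So $\Stap(W)$ is aspherical,
and no argument with higher homotopy groups could show that it is not contractible.
\end{remark}

\section{Stability spaces of tori with one boundary component}

Fix $m\geq1$.
Let $W_m$ be the potential of a triangulation of the torus $\surf_m$
with one boundary component and $m$ marked points on it.
It is rigid and Jacobi-finite (\cite{L}).
The triangulation has $\nu=m+2$ triangles.
Recall that a group is of type $F_k$ if it has a classifying space with finite $k$-skeleton.

\begin{theorem}\label{thm:tori}
The space $\Stap(W_m)$ is $(m-1)$-connected, and $H_m(\Stap(W_m);\ZZ)$ has infinite rank.
The group $\Br(W_m)$ is of type $F_{m+1}$ but not of type $F_{m+2}$.
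\end{theorem}

\subsection{Framed differentials}

Consider quadratic differentials on curves of genus one with $\nu$ simple zeros and
one pole of order $\nu$.
A \emph{framing} is an isotopy class of diffeomorphisms from $\surf_m$,
decorated with $\nu$ interior points, to the real blow-up of the curve at the pole,
which send the decorations to the zeros and the marked points to the asymptotic horizontal directions.
The surface braid group $B_\nu(\surf_m)$ acts on the space of framed differentials.
We use the following consequence of \cite{BS} and \cite{Q1}, given in \cite[Sec.~4]{KQ2}:
\emph{$\Stap(W_m)$ is isomorphic to a connected component of this space,
and $\Br(W_m)$ to the stabiliser of that component in $B_\nu(\surf_m)$.}

Fix an elliptic curve $E=\CC/\Lambda$ and set
\[
  C=\{z\in\CC^\nu : z_i\notin\Lambda,\ z_i-z_j\notin\Lambda\text{ for } i\neq j\},
  \qquad C_c=C\cap\{z_1+\dots+z_\nu=c\}.
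\]
The space $C$ covers the configuration space of $\nu$ points in $E\setminus0$,
so its universal cover $\widetilde C$ is contractible.
Let $\widetilde C_c$ be the preimage of $C_c$ in $\widetilde C$.

A differential is determined up to scale by its divisor.
If the pole is taken as the origin, then the only condition on the zeros is that their sum vanishes.
Hence the framed differentials form a principal $\CC$-bundle over the corresponding locus
in the Teichm\"uller space $\mathcal T_{1,\nu+1}$;
here $\CC$ acts by rescaling the differential and turning the framing with it.
Identifying all lattices with $\Lambda$ by real linear maps, we get
$\mathcal T_{1,\nu+1}\cong\mathcal T_{1,1}\times\widetilde C$,
and the locus becomes
\begin{equation}\label{eq:locus}
  \mathcal T_{1,1}\times\coprod_{\lambda\in\Lambda}\widetilde C_\lambda .
\end{equation}
The group $B_\nu(\surf_m)$ permutes the $\widetilde C_\lambda$ transitively,
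through the homomorphism $B_\nu(\surf_m)\to\Lambda$ which adds the homology classes of the strands.

\subsection{The sum map}

The space $C$ is the complement of a locally finite hyperplane arrangement.
On each flat of positive dimension, some block of coordinates can be translated freely,
so the sum is not constant.
The flats of dimension zero are the points of $\Lambda^\nu$.
Near each of these, $C$ is modelled on
\[
  M=\{z\in\CC^\nu : z_i\neq0,\ z_i\neq z_j \text{ for } i\neq j\}\cong\CC^*\times\PP M .
\]
This is a braid arrangement complement.
In particular, $M$ and $\PP M$ are aspherical, and $H_\nu(M)$ and $H_{\nu-1}(\PP M)$ are non-zero.
Put $M_c=M\cap\{\sum z_i=c\}$.
The hyperplane defining $M_1$ is transverse to all flats, including those at infinity,
and so is the hyperplane defining $\PP M_0\subset\PP M$.
By the Lefschetz theorem for arrangement complements (see \cite{DP}), up to homotopy,
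\begin{equation}\label{eq:Lef}
  M=M_1\cup(\text{$\nu$-cells}),\qquad
  \PP M=\PP M_0\cup(\text{$(\nu-1)$-cells}).
\end{equation}
At least one cell occurs in each case,
since $M_1$ and $\PP M_0$ are affine of dimensions $\nu-1$ and $\nu-2$.

The sum map $E^\nu\to E$ is proper,
and it is a submersion on every stratum except the origin.
Thom's isotopy lemma and the conical structure at the origin (\cite{GM}) therefore
give the usual decompositions, which we lift to $C$. Up to homotopy:
\begin{enumerate}
\item for $c\notin\Lambda$, the space $C$ is obtained from $C_c$ by gluing on
a copy of $M$ along $M_1$, for each point of $\Lambda^\nu$;
\item the space $C$ is obtained from $C_0$ by gluing on a copy of $M$ along $M_0$,
for each point of $\Lambda^\nu$ with sum zero,
and then a copy of $M$ along $M_1$, for each other point.
\end{enumerate}
The same holds modulo the subgroup $\Lambda_0\subset\Lambda^\nu$ of vectors with sum zero.

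\begin{proof}[Proof of Theorem~\ref{thm:tori}]
By \eqref{eq:Lef}, the pairs $(M,M_0)$ and $(M,M_1)$ are both $m$-connected.
So $(C,C_0)$ is $m$-connected, by $2^\circ$.
Since $\widetilde C$ is contractible, $\widetilde C_0$ is $(m-1)$-connected.
In particular it is connected, and \eqref{eq:locus} gives
\[
  \Stap(W_m)\simeq\widetilde C_0,\qquad
  \Br(W_m)\cong\ker\bigl(B_\nu(\surf_m)\to\Lambda\bigr).
\]

Next we localise, as in \cite{C1}.
For a small ball $\mathbb B$ about the origin, the composite of the inclusions
\[
  (M\cap\mathbb B,\,M_0\cap\mathbb B)\subset(C,C_0)\subset(M,M_0)
\]
is a homotopy equivalence of pairs.
So the preimage of $M_0$ in the universal cover of $M$ is a homotopy retract of $\widetilde C_0$.
This preimage is homotopy equivalent to the preimage $X$ of $\PP M_0$
in the contractible universal cover $\widetilde{\PP M}$.
By \eqref{eq:Lef}, the group
\[
  H_m(X)\cong H_{\nu-1}(\widetilde{\PP M},X)
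\]
is a non-zero free module over the group ring of the infinite group $\pi_1(\PP M)$.
Hence $H_m(\widetilde C_0)$ has infinite rank.

Finally, the pure braids in $\Br(W_m)$ form a subgroup $G$ of finite index,
with classifying space $C/\Lambda_0$.
By $1^\circ$ and \eqref{eq:Lef}, this space is obtained from $C_c/\Lambda_0$
by attaching infinitely many $\nu$-cells.
But $C_c/\Lambda_0$ is an algebraic variety, so it has the homotopy type of a finite complex.
Thus $G$ is of type $F_{\nu-1}$, while $H_\nu(G;\QQ)$ is infinite dimensional.
So $G$, and with it $\Br(W_m)$, is of type $F_{m+1}$ and not of type $F_{m+2}$.
\end{proof}

\section{Braid groups with no finite presentation}

The groups in Theorem~\ref{thm:tori} are all finitely presented.
To see that this also fails in general, let $Q^\square$ be the quiver with arrows
\[
  a_1,a_2\colon1\to2,\qquad b_1,b_2\colon2\to3,\qquad
  c_1,c_2\colon3\to4,\qquad d_1,d_2\colon4\to1 .
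\]
With the potential $W^\square=\sum\epsilon_{ik}\epsilon_{jl}\,a_ib_jc_kd_l$,
where $\epsilon$ is the alternating symbol,
it describes the sheaves on local $\PP^1\times\PP^1$ supported on the zero section.

\begin{theorem}\label{thm:nfp}
Suppose that $Q$ contains $Q^\square$ as a full subquiver and that $W$ is non-degenerate,
or that $(Q,W)=(Q^\square,W^\square)$.
Then $\Br(W)$ is not finitely presented.
\end{theorem}

Let $R_k$ be the space of binary forms of degree $k$.
For $k\geq0$, let $A^k$ be the Kronecker module $R_{k-1}\rightrightarrows R_k$
on the vertices $1,2$, whose arrows multiply by the two variables.
Let $B^k$ be the same module on the vertices $3,4$.
Put $A^{-1}=S_1[-1]$ and $B^{-1}=S_3[-1]$.
A Kronecker subquiver carries no potential, so for every $W$ we have the familiar recursion
\[
  A^{k+1}=\phi_{A^k}^{-1}(A^{k-1}[1]),\qquad B^{k+1}=\phi_{B^k}^{-1}(B^{k-1}[1]).
\]
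Thus these objects are standard, and the commutator of $\phi_{A^k}$ and $\phi_{B^k}$
is given by a word $w_k\in\mathbb F$ which does not depend on $W$.

\begin{lemma}\label{lem:divisors}
For $k\geq1$, there is a hypersurface $\Delta_k$ in the space $\CC^{16}$ of quartic potentials
on $Q^\square$ such that $w_k$ is a relation for $W$ if and only if
the corresponding part of $W$ lies outside $\Delta_k$.
The union of the $\Delta_k$ is Zariski dense and does not contain $W^\square$.
\end{lemma}

\begin{proof}
Write the relevant part of $W$ as $\sum\omega_{ijhl}\,a_ib_jc_hd_l$.
Since $A^k$ and $B^k$ have disjoint supports, $\Hom^\bullet(A^k,B^k)$ is the cohomology of
the two-term complex
\begin{equation}\label{eq:complex}
  \Hom(R_k,R_{k-1})^{\oplus2}\longrightarrow\Hom(R_{k-1},R_k)^{\oplus2},
\end{equation}
whose terms come from the arrows $b_j$ and $d_l$,
and whose differential evaluates the relations $\sum_{i,j,h}\omega_{ijhl}\,a_ib_jc_h$.
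Let $\Delta_k$ be the zero set of its determinant.
The criterion for $w_k$ to be a relation is then Lemma~\ref{lem:criterion}.

Regard the $a_i$ and $c_h$ as homogeneous coordinates on $\PP^1\times\PP^1$.
Then a quartic potential is the same as a map
\[
  \Phi=\Bigl(\sum\nolimits_{i,h}\omega_{ijhl}\,a_ic_h\Bigr)_{l,j}\colon
  \OO(-1,-1)^{\oplus2}\longrightarrow\OO^{\oplus2}.
\]
After twisting by $\OO(-k-1,k)$, both bundles have cohomology only in degree $1$,
and the induced map is \eqref{eq:complex}.
So, if $\Phi$ is injective with cokernel $L$,
then $\Phi\notin\Delta_k$ if and only if $L(-k-1,k)$ is acyclic.
For $W^\square$, the sheaf $L(-k-1,k)$ is two copies of the line bundle of degree $-1$
on the diagonal, which is acyclic.

Choose a smooth curve $E$ of bidegree $(2,2)$ on which $\OO_E(1,-1)$ is not torsion.
(Embed an elliptic curve by two line bundles of degree $2$ with non-torsion difference.)
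For $l\geq1$, the line bundle $L_l=\OO_E(l+1,-l)$ has degree $2$,
so it is generated by its two sections.
The kernel $N$ of $\OO^{\oplus2}\to L_l$ is a vector bundle of rank $2$,
and $N$, $N(-1,0)$ and $N(0,-1)$ are all acyclic.
Since $\OO(-1,-1),\OO,\OO(1,0),\OO(0,1)$ is a full exceptional collection,
it follows that $N\cong\OO(-1,-1)^{\oplus2}$.
Thus $L_l$ is the cokernel of some $\Phi_l$.
As $L_l(-k-1,k)=\OO_E(l-k,k-l)$, we have $\Phi_l\in\Delta_k$ if and only if $k=l$.
So each $\Delta_k$ has an irreducible component which lies in no other $\Delta_l$,
and infinitely many distinct irreducible hypersurfaces have dense union.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nfp}]
We claim that every $w_k$ is a relation for $W$.
For $W^\square$ this is part of Lemma~\ref{lem:divisors}, so let $W$ be non-degenerate.
We show by induction that, for each $k\geq0$, some heart in $\EGp(W)$ has
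\[
  A^{k-1}[1],\quad A^k,\quad B^{k-1}[1],\quad B^k
\]
among its simples. For $k=0$ take $\h_W$.
Note that $\chi(A^k,B^l)=2(k-l)$.
So, by Proposition~\ref{pp:facts}, the forward tilt at $A^k$ replaces $A^{k-1}[1]$ by $A^{k+1}$
and leaves $B^{k-1}[1]$ and $B^k$ unchanged.
The next forward tilt, at $B^k$, replaces $B^{k-1}[1]$ by $B^{k+1}$
and leaves $A^k[1]$ and $A^{k+1}$ unchanged.
This completes the induction.
Now $A^k$ and $B^k$ are simples of a reachable heart with $\chi(A^k,B^k)=0$.
Hence $\Hom^\bullet(A^k,B^k)=0$, which proves the claim.

Suppose that $\Br(W)$ is finitely presented.
Then the relations for $W$ are normally generated by finitely many of them.
By Lemma~\ref{lem:open}, these remain relations for all potentials in a non-empty
Zariski open set, defined by finitely many coefficients.
So every $w_k$ is a relation throughout this open set,
contrary to Lemma~\ref{lem:divisors}.
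\end{proof}

Combining Theorems~\ref{thm:tori} and~\ref{thm:nfp}, we obtain the following.

\begin{corollary}
For every $k\geq1$, there is a connected quiver with a non-degenerate potential
whose Seidel--Thomas braid group is of type $F_k$ but not of type $F_{k+1}$.
\end{corollary}

\end{document}
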